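\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title[The $W^{s,n/s}$-harmonic map flow]{Existence and uniqueness for the $W^{s,n/s}$-harmonic map flow into general manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\aleq}{\precsim}
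\newcommand{\ageq}{\succsim}
\newcommand{\brac}[1]{\left(#1\right)}

\begin{document}
\sloppy

\begin{abstract}
We study the $L^2$-gradient flow of the conformally invariant $W^{s,n/s}$-energy for maps into a closed manifold. For every dimension $n$, every $s\in(0,1)$, every target, and every initial map of finite energy, there is exactly one global weak solution whose energy does not increase and which is continuous in space at almost every time. It is locally H\"older continuous away from finitely many times. For general targets such a theory was available only for $n=1$, $s=\frac12$.

The result also holds for measurable kernels and on Ahlfors regular domains. For homogeneous targets a fractional div-curl estimate shows that the continuity assumption is automatic.

For other targets this assumption cannot be dropped in this generality: if $n/s>3$, there are kernels arbitrarily close to the standard one which admit a discontinuous critical point with values in an ellipse.
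\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The harmonic map flow deforms a map $u_0$ from a closed manifold $\Sigma$ into a closed manifold $\n\subset\R^N$ along the negative $L^2$-gradient of the Dirichlet energy,
\begin{equation}\label{eq:hmf}
 \partial_tu-\Delta u\perp T_u\n,\qquad u(0)=u_0.
\end{equation}
If $\Sigma$ is a surface, the energy is conformally invariant and the Cauchy problem is uniquely solvable in the energy space \cite{Struwe85,Freire}.

\begin{theorem}[Struwe, Freire]\label{th:classical}
Let $\dim\Sigma=2$. For every $u_0\in W^{1,2}(\Sigma,\n)$ there is exactly one global weak solution of \eqref{eq:hmf} with nonincreasing energy. For $t>0$ it is smooth away from finitely many points.
\end{theorem}

Some condition on the energy is needed for uniqueness \cite{BDH,Topping}, but small upward jumps may be allowed \cite{Rupflin}. We prove a counterpart of Theorem~\ref{th:classical} for the Gagliardo energies
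\begin{equation}\label{eq:gagliardo}
 \frac1p\int_\Sigma\int_\Sigma\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy,\qquad n=\dim\Sigma,\quad s\in(0,1),
\end{equation}
in the whole conformal range $sp=n$. We first recall what is known for related flows.

\subsection*{The $n$-harmonic map flow}
For $n\ge3$ the conformally invariant local energy is $\int|\nabla u|^n$. Hungerb\"uhler \cite{Hungerbuehler} constructed global weak solutions of its gradient flow, for general targets, with finitely many singular times. His argument rests on estimates for the differentiated equation. The estimates in this article do not differentiate the equation in space.

\subsection*{The half-harmonic map flow}
For $n=1$, $s=\frac12$, $p=2$ the critical points of \eqref{eq:gagliardo} are the half-harmonic maps of Da Lio and Rivi\`ere \cite{DLR}, and on the circle the flow is
\[
 \partial_tu+(-\Delta)^{\frac12}u\perp T_u\n.
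\]
Existence, regularity, and uniqueness were obtained by Wettstein \cite{Wettstein1,Wettstein2}, Struwe \cite{Struwe24}, and Wright \cite{Wright}. This is the only conformal case in which the leading operator is linear. The equation with $(\partial_t-\Delta)^s$ in place of $\partial_t+(-\Delta)^s$ is treated in \cite{HSSW,DHSW}; it is not the $L^2$-gradient flow of \eqref{eq:gagliardo}.

\subsection*{The $W^{s,p}$-harmonic map flow into homogeneous manifolds}
For general exponents, Schikorra, Sire, and Wang \cite{SSW} constructed global weak solutions when $\n$ is a sphere or a homogeneous manifold. See also \cite{KNS} for regularity results with sphere targets. The symmetries of the target turn the equation into a family of conservation laws, and these pass to weak limits. In the conformal case the same conservation laws give continuity of critical points \cite{Schikorra15,MS18}.

This leaves open whether the flow exists for a general target. To our knowledge this was not known for any conformal pair $(n,s)\neq(1,\frac12)$. For these pairs, uniqueness and regularity of the flow were open even for spheres.

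\subsection*{Outline of the article}
In Section~\ref{s:results} we state the main result, Theorem~\ref{th:main}, and two results on its uniqueness class. Section~\ref{s:elliptic} contains a decay estimate on time slices. The central step is the stability estimate of Section~\ref{s:stability}. It yields both uniqueness and regularity, and Theorem~\ref{th:main} follows in Section~\ref{s:proof}.

Homogeneous targets are treated in Section~\ref{s:homog} with a fractional div-curl estimate. In Section~\ref{s:example} we construct a discontinuous critical point. The proofs of two lemmas are given in the appendices.

\section{The \texorpdfstring{$W^{s,n/s}$}{W(s,n/s)}-harmonic map flow and its Cauchy problem}\label{s:results}
Throughout, $n\ge1$, $s\in(0,1)$, and $p=\frac ns>n$. Let $X$ be a compact metric space with a Borel measure $dx$. We write $|x-y|$ for the distance. Let $K$ be a symmetric measurable function on $X\times X$. We assume that
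\begin{equation}\label{eq:setting}
 \Lambda^{-1}r^n\le|B(x,r)|\le\Lambda r^n\quad(0<r\le1),\qquad
 \Lambda^{-1}\le|x-y|^{2n}K(x,y)\le\Lambda .
\end{equation}
The main example is \eqref{eq:gagliardo}, that is, $X=\Sigma$ and $K=|x-y|^{-2n}$. The target $\n\subset\R^N$ is a smooth closed submanifold. We denote by $\Pi(a)$ and $\Pi^\perp(a)$ the projections onto $T_a\n$ and its orthogonal complement, and by $\pi$ the nearest point projection. Unless stated otherwise, constants depend only on $X,n,s,\Lambda,\n$.

We use the notation
\[
 \dd g(x,y):=g(x)-g(y),\qquad d\mu:=K(x,y)\,dx\,dy,\qquad J(\xi):=|\xi|^{p-2}\xi,
\]
\[
 [g]:=\|\dd g\|_{L^p(\mu)},\qquad e(g)(x):=\int_X|\dd g(x,y)|^pK(x,y)\,dy .
\]
The space $W^{s,p}$ consists of all $g\in L^p(X)$ with $[g]<\infty$. The energy and its first variation are
\[
 \E(u):=\frac1p[u]^p,\qquad \E'(u)[\vp]=\iint J(\dd u)\cdot\dd\vp\,d\mu .
\]
A map $u\in W^{s,p}(X,\n)$ has \emph{tension} $f\in L^2(X,\R^N)$ if
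\begin{equation}\label{eq:tension}
 \E'(u)[\Pi(u)\vp]=-\int_Xf\cdot\vp\qquad\text{for all }\vp\in W^{s,p}\cap L^\infty(X,\R^N).
\end{equation}
A \emph{weak solution} of the flow on $[0,T)$ is a map $u\in H^1_{loc}([0,T);L^2)$ such that $u(t)\in W^{s,p}(X,\n)$ has locally bounded energy and $u(t)$ has tension $\partial_tu(t)$ for almost every $t$. We say that $u$ has \emph{continuous slices} if $u(t)\in C^0(X)$ for almost every $t$. No modulus of continuity is assumed. A weak solution is \emph{admissible} if it has continuous slices and $t\mapsto\E(u(t))$ is nonincreasing.

\begin{theorem}[Existence, uniqueness, and regularity]\label{th:main}
There is $\eps>0$ with the following property. For every $u_0\in W^{s,p}(X,\n)$ there is exactly one admissible solution $u$ on $[0,\infty)$ with $u(0)=u_0$. There are times $0=T_0<T_1<\dots<T_m<T_{m+1}=\infty$, with $0\le m\le\E(u_0)/\eps$, such that
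\begin{enumerate}
\item $u$ is locally H\"older continuous on $X\times(T_i,T_{i+1})$;
\item $u\in C^0([T_i,T_{i+1});W^{s,p})$, and on this interval
\[
 \E(u(t))+\int_{T_i}^t\|\partial_tu\|_{L^2}^2=\E(u(T_i));
\]
\item at each of $T_1,\dots,T_m$ the energy drops by at least $\eps$.
\end{enumerate}
Moreover, $u$ coincides with every weak solution $v$ with continuous slices such that $v(0)=u_0$ and
\begin{equation}\label{eq:jumps}
 \limsup_{t\downarrow t_0}\E(v(t))<\E(v(t_0))+\eps\qquad\text{for all }t_0\ge0 .
\end{equation}
\end{theorem}

For spheres, and more generally for equivariantly embedded homogeneous manifolds, continuity of the slices need not be assumed.

\begin{theorem}[Homogeneous targets]\label{th:homog}
Assume that a closed subgroup of $O(N)$ acts transitively on $\n$. Then every map in $W^{s,p}(X,\n)$ with tension in $L^2$ is H\"older continuous. In particular, the solution in Theorem~\ref{th:main} is the only weak solution with initial value $u_0$ and nonincreasing energy.
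\end{theorem}

This already fails when a circle is replaced by an ellipse.

\begin{theorem}[A discontinuous critical point]\label{th:example}
Let $X=\Sp^n$ and $p>3$, and let $\n$ be a closed curve of nonconstant curvature. For every $\vartheta\in(0,1)$ there are a symmetric kernel $K$ with
\[
 1-\vartheta\le|x-y|^{2n}K(x,y)\le1+\vartheta
\]
and a discontinuous map $u_0\in W^{s,p}(\Sp^n,\n)$ with tension zero. In particular, there are two different weak solutions with initial value $u_0$ and nonincreasing energy.
\end{theorem}

\begin{remark}
We do not decide whether the slices are automatically continuous for the standard kernel and a general target. For time-independent solutions this is the regularity problem for $W^{s,n/s}$-harmonic maps, see \cite{MS23}. Our results do not cover the supercritical range $sp<n$.
\end{remark}

In the proof of Theorem~\ref{th:main} the geometry of the target enters through the fact that secants are tangential up to a quadratic error,
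\begin{equation}\label{eq:secant}
 |\Pi^\perp(a)(a-b)|\aleq|a-b|^2\qquad\text{for }a,b\in\n .
\end{equation}
This follows from the Taylor expansion of $\pi$. As in \cite[Appendix A]{MS18}, we use it to rewrite the equation. Set
\[
 \lambda_u(x):=2\int_X\Pi^\perp(u(x))\,J(\dd u(x,y))\,K(x,y)\,dy .
\]

\begin{lemma}\label{la:equation}
For $u,v\in W^{s,p}(X,\n)$ we have
\begin{equation}\label{eq:lambda}
 |\lambda_u|\le C_\n\,e(u),\qquad|\lambda_u\cdot(u-v)|\aleq e(u)\,|u-v|^2 .
\end{equation}
The map $u\mapsto\lambda_u$ is continuous from $W^{s,p}(X,\n)$ to $L^1$. Equation \eqref{eq:tension} is equivalent to
\begin{equation}\label{eq:EL}
 \E'(u)[\vp]=\int_X(\lambda_u-f)\cdot\vp\qquad\text{for all }\vp\in W^{s,p}\cap L^\infty(X,\R^N).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:secant}, $|\Pi^\perp(u(x))J(\dd u)|\aleq|\dd u|^p$. This gives the first bound and, by Vitali's theorem, the continuity. Since $\lambda_u$ is normal, \eqref{eq:secant} also gives the second bound. Finally,
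\[
 J(\dd u)\cdot\dd(\Pi^\perp(u)\vp)=\Pi^\perp(u(x))J(\dd u)\cdot\vp(x)-\Pi^\perp(u(y))J(\dd u)\cdot\vp(y).
\]
Both terms are in $L^1(\mu)$. Interchanging $x$ and $y$ in the second one gives $\E'(u)[\Pi^\perp(u)\vp]=\int\lambda_u\cdot\vp$.
\end{proof}

We may assume $C_\n\ge1$, and we set $\kappa_0:=\frac1{4C_\n}$.

\section{A decay estimate for continuous maps with square integrable tension}\label{s:elliptic}
We measure concentration of energy by
\[
 \Co(g,r):=\sup_{x\in X}\int_{B(x,r)}e(g),\qquad
 \Sm(g,r):=\iint_{\{|x-y|<r\}}|\dd g|^p\,d\mu .
\]
For $g\in W^{s,p}$ both tend to zero as $r\to0$. By covering, $\Co(g,2r)\aleq\Co(g,r)$. Using \eqref{eq:setting} we fix $L\ge8$ such that $|B(x,Lr)\setminus B(x,r)|\ge r^n$ for $r\le r_0:=1/L$.

\begin{proposition}\label{pr:elliptic}
There are $\delta_0,\alpha\in(0,1)$ such that the following holds. Let $u\in W^{s,p}(X,\n)$ be continuous with tension $f$, and assume that for some $R\le r_0$ and $\delta\le\delta_0$,
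\[
 \Co(u,R)\le\delta^p,\qquad R^{\frac n2}\|f\|_{L^2}\le\delta^p .
\]
Then
\[
 \Co(u,r)^{\frac1p}+\sup_{|x-y|\le r}|\dd u|\aleq\delta\brac{\frac rR}^\alpha\qquad\text{for }r\le8R .
\]
\end{proposition}

\begin{corollary}\label{co:compact}
Let $R,M>0$. The continuous maps $u\in W^{s,p}(X,\n)$ with $\Co(u,R)\le\delta_0^p$ and with tension $\|f\|_{L^2}\le M$ form a bounded subset of $C^{0,\alpha}$ and a relatively compact subset of $W^{s,p}$.
\end{corollary}
\begin{proof}
The H\"older bound follows from Proposition~\ref{pr:elliptic} after decreasing $R$, and the energy is bounded by covering. Let $u_k$ be such maps, with $u_k\to u$ uniformly and weakly in $W^{s,p}$. Testing \eqref{eq:EL} with $u_k-u$ gives $[u_k]^p\le[u_k]^{p-1}[u]+o(1)$. Hence $[u_k]\to[u]$, and uniform convexity gives strong convergence.
\end{proof}

\subsection{Averages and hole filling}
All radii below are bounded by a fixed constant, so that $|B(x,r)|\approx r^n$. Since $p>n$,
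\begin{equation}\label{eq:kernel}
 \int_{|x-y|\ge r}K\,dy\aleq r^{-n},\qquad\int_{|x-y|\le r}|x-y|^pK\,dy\aleq r^{p-n}.
\end{equation}
If $Z\subset B(x,Lr)$ and $|Z|\ageq r^n$, Jensen's inequality gives, for the mean value $(g)_Z$,
\begin{equation}\label{eq:jensen}
 \int_X|g(y)-(g)_Z|^p\frac{r^n\,dy}{(r+|x-y|)^{2n}}\aleq\int_Ze(g).
\end{equation}
Define
\[
 A_rg(x):=\frac{\int(r-|x-y|)_+\,g(y)\,dy}{\int(r-|x-y|)_+\,dy},\qquad
 \Os_rg(x):=\brac{\fint_{B(x,r)}\fint_{B(x,r)}|\dd g|^p}^{\frac1p}.
\]
From the definitions and Jensen's inequality,
\begin{equation}\label{eq:osc}
\begin{gathered}
 \Os_rg(x)^p\aleq\iint_{B(x,r)^2}|\dd g|^p\,d\mu\le\Co(g,r),\qquad
 \|A_rg-g\|_{L^p}^p\aleq r^n\,\Sm(g,r),\\
 |A_rg(x)-g(x)|^p+\Os_{2r}g(x)^p\aleq r^ne(g)(x).
\end{gathered}
\end{equation}
The weights are Lipschitz in $(x,r)$, so
\begin{equation}\label{eq:lip}
 |A_rg(x)-A_{r'}g(y)|\aleq\frac{|x-y|+|r-r'|}r\,\Os_{2r}g(x)\qquad\text{if }|x-y|+|r-r'|\le\frac r2 .
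\end{equation}
In particular $W^{s,p}$ embeds compactly into $L^p$. The next lemma is Widman's hole filling \cite{Widman}.

\begin{lemma}\label{la:hole}
Let $g\in W^{s,p}$ and $\ell\le r_0$. Assume that for all $x\in X$ and $r\le\ell$,
\begin{equation}\label{eq:hole}
 \int_{B(x,r)}e(g)\le C_1\int_{B(x,Lr)\setminus B(x,r)}e(g)+b\,r^{\frac n2}.
\end{equation}
Then $g$ has a continuous representative. With $C$ and $\alpha\in(0,1)$ depending on $C_1$,
\[
 \Co(g,r)+\sup_{|x-y|\le r}|\dd g|^p\le C\brac{\frac r\ell}^{\alpha p}\brac{\Co(g,\ell)+b\,\ell^{\frac n2}}\qquad\text{for }r\le L^2\ell .
\]
\end{lemma}
\begin{proof}
We have $\Co(g,r)\le\frac{C_1}{C_1+1}\Co(g,Lr)+br^{n/2}$, and iteration gives the bound for $\Co(g,r)$. For Lebesgue points with $|x-y|\le r$, telescoping \eqref{eq:lip} gives $|\dd g(x,y)|\aleq\sum_{j\ge0}\Co(g,2^{-j}r)^{1/p}$.
\end{proof}

We will verify \eqref{eq:hole} three times, always with the following notation. Given a bounded map $u\in W^{s,p}$ and a ball $B_r=B(x_0,r)$ with $r\le r_0$, let $\eta:X\to[0,1]$ be $\frac1r$-Lipschitz, with $\eta=1$ on $B_r$ and $\eta=0$ outside $B_{2r}$. Set
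\begin{equation}\label{eq:notation}
 Z:=B_{Lr}\setminus B_r,\qquad c:=(u)_Z,\qquad\Theta:=\int_Ze(u).
\end{equation}
Since $e(\eta)(y)\aleq r^n(r+|y-x_0|)^{-2n}$, estimate \eqref{eq:jensen} gives
\begin{equation}\label{eq:cutoff}
 \iint|u(y)-c|^p\,|\dd\eta|^p\,d\mu\aleq\Theta .
\end{equation}
Let $\vp=\eta^p(u-c)$. Then $\dd\vp=\eta(x)^p\dd u+(u(y)-c)\,\dd(\eta^p)$. If $\eta(x)\ge\eta(y)$, we have $|\dd(\eta^p)|\le p\,\eta(x)^{p-1}|\dd\eta|$, and by Young's inequality
\[
 J(\dd u)\cdot\dd\vp\ge\tfrac12\eta(x)^p|\dd u|^p-C|u(y)-c|^p|\dd\eta|^p .
\]
The left-hand side is symmetric in $x$ and $y$. Therefore
\begin{equation}\label{eq:cacc}
 \E'(u)[\eta^p(u-c)]\ge\frac12\int_X\eta^pe(u)-C\,\Theta .
\end{equation}

\subsection{Proof of Proposition~\ref{pr:elliptic}}
Let $\ell$ be the largest of the numbers $2^{-j}R$, $j\ge0$, such that $|\dd u(x,y)|\le\kappa_0$ whenever $|x-y|\le2L\ell$. It exists because $u$ is uniformly continuous. For $r\le\ell$ we have $|u-c|\le\kappa_0$ on $B_{2r}$. Thus \eqref{eq:EL} and \eqref{eq:lambda} give
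\[
 \E'(u)[\eta^p(u-c)]\le\frac14\int_X\eta^pe(u)+Cr^{\frac n2}\|f\|_{L^2}.
\]
Together with \eqref{eq:cacc} this is \eqref{eq:hole} with $b=C\|f\|_{L^2}$. By Lemma~\ref{la:hole}, $|\dd u|\le C\delta$ for $|x-y|\le4L\ell$. If $C\delta_0\le\kappa_0$, the maximality of $\ell$ forces $\ell=R$. The claim now follows from Lemma~\ref{la:hole}.\qed

\section{Stability and regularity of solutions that do not concentrate}\label{s:stability}
Let $I=[t_0,t_0+\tau]$ with $r:=\tau^{1/n}\le r_0$, and let $I^+$ be the second half of $I$. We call a weak solution $u$ with continuous slices \emph{$\delta$-small on $I$} if
\[
 \sup_{t\in I}\big(\Sm(u(t),r)+\Co(u(t),r)\big)\le\delta^p,\qquad\int_I\|\partial_tu\|_{L^2}^2\le\delta^{2p}.
\]
For two solutions $u,v$ we set $w:=u-v$, $q:=|\dd u|+|\dd v|$, and
\[
 D:=\iint\big(J(\dd u)-J(\dd v)\big)\cdot\dd w\,d\mu,\qquad H:=\int_X\big(e(u)+e(v)\big)|w|^2 .
\]
The usual inequalities for $J$ give $D\approx\iint q^{p-2}|\dd w|^2d\mu$ and $|J(\dd u)-J(\dd v)|\aleq q^{p-2}|\dd w|$.

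\begin{proposition}[Stability]\label{pr:stability}
There is $\delta\in(0,\delta_0]$ such that, if $u$ and $v$ are $\delta$-small on $I$, then
\[
 \|w(t_2)\|_{L^2}^2+\int_{t_1}^{t_2}(D+H)\,dt\le\frac32\,\|w(t_1)\|_{L^2}^2\qquad\text{for all }t_1\le t_2\text{ in }I^+ .
\]
\end{proposition}

The factor $\frac32$ is less than $2$, and this will give uniqueness for discontinuous initial maps. For $p\le2$ the curvature term $H$ can be absorbed on each time slice. For $p>2$ the diffusion degenerates, and we use a weighted $L^2$-distance instead. The idea of a weight that is convex in the target goes back to J\"ager and Kaul \cite{JK}. It requires that the solution stays uniformly close to a fixed map. The next lemma provides this, and we prove it in Section~\ref{s:confine}.

\begin{lemma}\label{la:confine}
Let $\kappa\in(0,\kappa_0]$, and let $\delta$ be sufficiently small depending on $\kappa$. If $u$ is $\delta$-small on $I$, then $\bar u:=A_ru(t_0)$ satisfies
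\[
 e(\bar u)\le C\,\frac{\delta^p}\tau\quad\text{on }X,\qquad|u-\bar u|\le\kappa\quad\text{a.e. on }X\times I^+ .
\]
Here $C$ does not depend on $\kappa$.
\end{lemma}

In both proofs we use the radius $\varrho(t)\le r$ defined by
\begin{equation}\label{eq:rho}
 \varrho(t)^{-n}:=\frac1\tau+\frac{\|\partial_tu\|_{L^2}^2+\|\partial_tv\|_{L^2}^2}{\delta^{2p}},\qquad\text{so that}\quad\int_I\varrho^{-n}\,dt\le3 .
\end{equation}
In Lemma~\ref{la:confine} we take $v=u$. For almost every $t$, Proposition~\ref{pr:elliptic} applies to $u(t)$ and $v(t)$ with $R=\varrho(t)$. All differentiations in time below are justified because $u,v\in H^1(I;L^2)\cap L^\infty$.

\begin{proof}[Proof of Proposition~\ref{pr:stability} for $p\le2$]
Testing both equations with $w$ and using \eqref{eq:lambda}, we find
\begin{equation}\label{eq:basic}
 \frac12\frac d{dt}\|w\|_{L^2}^2+D\le CH .
\end{equation}
Fix $t$, and let $\nu:=(e(u)+e(v))\,dx$ and $\varrho_j:=2^{-j}\varrho$. Cover $X$ by balls $B_i$ of radius $\varrho_j$ such that the balls $3B_i$ have bounded overlap. Then $\nu(3B_i)\aleq\delta^p2^{-\alpha pj}$. By \eqref{eq:lip}, \eqref{eq:osc}, and H\"older's inequality, we have on $B_i$
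\[
 |A_{\varrho_j}w-A_{\varrho_{j+1}}w|^2\aleq\brac{\iint_{(3B_i)^2}|\dd w|^pd\mu}^{\frac2p}
 \aleq\nu(3B_i)^{\frac2p-1}\iint_{(3B_i)^2}q^{p-2}|\dd w|^2d\mu .
\]
Hence $\|A_{\varrho_j}w-A_{\varrho_{j+1}}w\|_{L^2(\nu)}^2\aleq\delta^22^{-2\alpha j}D$. The covering for $j=0$ also gives $\|A_\varrho w\|_{L^2(\nu)}^2\aleq\delta^p\varrho^{-n}\|w\|_{L^2}^2$. Summing in $j$,
\[
 H\aleq\delta^2D+\delta^p\varrho^{-n}\|w\|_{L^2}^2 .
\]
For small $\delta$, \eqref{eq:basic} becomes $\frac d{dt}\|w\|_{L^2}^2+D+H\le C\delta^p\varrho^{-n}\|w\|_{L^2}^2$. We conclude with \eqref{eq:rho} and Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:stability} for $p>2$]
We will choose, in this order, $\Gamma\ge1$, then $\kappa$ with $2\Gamma\kappa^2\le\frac14$, and then $\delta$. Take $\bar u,\bar v$ from Lemma~\ref{la:confine} and set
\[
 z:=u-\bar u,\qquad\tilde z:=v-\bar v,\qquad\Psi:=1+\Gamma(|z|^2+|\tilde z|^2).
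\]
On $I^+$ we have $1\le\Psi\le\frac54$ and
\[
 \frac12\frac d{dt}\int\Psi|w|^2=\int\Psi w\cdot\partial_tw+\Gamma\int|w|^2\brac{z\cdot\partial_tu+\tilde z\cdot\partial_tv}.
\]

For the first term we test both equations with $\Psi w$. We have $\dd(\Psi w)=\Psi(x)\dd w+w(y)\dd\Psi$ and $|\dd\Psi|\le2\Gamma\kappa(q+\bar q)$, where $\bar q:=|\dd\bar u|+|\dd\bar v|$. Since $p>2$,
\[
 q^{p-2}|\dd w|\,|w(y)|\,(q+\bar q)\aleq q^{p-2}|\dd w|^2+|w(y)|^2(q^p+\bar q^{\,p}).
\]
With \eqref{eq:lambda} we obtain, for a constant $C_2$ independent of $\Gamma$ and $\kappa$,
\[
 \int\Psi w\cdot\partial_tw\le-D+C_2H+C\,\Gamma\kappa\brac{D+H+\frac{\delta^p}\tau\|w\|_{L^2}^2}.
\]

For the second term we test the equation of $u$ with $|w|^2z$. From
\[
 \dd(|w|^2z)=|w(x)|^2(\dd u-\dd\bar u)+z(y)\,\dd(|w|^2)
\]
and Young's inequality we get
\[
 J(\dd u)\cdot\dd(|w|^2z)\ge|w(x)|^2\brac{\tfrac12|\dd u|^p-C|\dd\bar u|^p}-\kappa\,q^{p-1}|\dd w|\big(|w(x)|+|w(y)|\big).
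\]
The integral of the last term is at most $C\kappa(D+H)$, and so is $\int|w|^2|\lambda_u\cdot z|$. The same holds for $v$. Altogether,
\[
 \frac12\frac d{dt}\int\Psi|w|^2\le-D+\brac{C_2-\frac\Gamma2}H+C\,\Gamma\kappa\,(D+H)+C\,\Gamma\frac{\delta^p}\tau\|w\|_{L^2}^2 .
\]
Take $\Gamma=2C_2+4$ and $C\Gamma\kappa\le\frac12$. Gronwall's lemma gives the claim with the factor $\frac54e^{C\Gamma\delta^p}$, which is at most $\frac32$ for small $\delta$.
\end{proof}

From now on $\delta$ is the constant of Proposition~\ref{pr:stability}, except in Section~\ref{s:confine}. By \eqref{eq:kernel}, maps into $\n$ satisfy
\begin{equation}\label{eq:CS}
 \Co(u,r)\le\Sm(u,R)+C\brac{\frac rR}^n .
\end{equation}
Consequently, if a weak solution with continuous slices satisfies
\begin{equation}\label{eq:nonconc}
 \Sm(u(t),R)\le\frac{\delta^p}3
\end{equation}
for some $R>0$ and all $t$ in a compact interval, then it is $\delta$-small on all sufficiently short subintervals.

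\begin{corollary}[Regularity]\label{co:regular}
Let $u$ be a weak solution with continuous slices. Assume that \eqref{eq:nonconc} holds for some $R>0$ and all $t$ near $t_*>0$. Then, near $t_*$, the map $u$ is H\"older continuous in space and time, $t\mapsto u(t)$ is continuous in $W^{s,p}$, and
\[
 \E(u(t_2))-\E(u(t_1))=-\int_{t_1}^{t_2}\|\partial_tu\|_{L^2}^2 .
\]
\end{corollary}
\begin{proof}
Choose a short interval $I$ whose last quarter $I'$ contains $t_*$ in its interior, such that $u$ and $v:=u(\cdot+h)$ are $\delta$-small on $I$ for all small $h>0$. In this proof constants may depend on $I$. Since $\int_I\|w\|_{L^2}^2\aleq h^2$, we have $\|w\|_{L^2}\aleq h$ at some time in the third quarter of $I$. By Proposition~\ref{pr:stability},
\begin{equation}\label{eq:timediff}
 \sup_{I'}\|w\|_{L^2}^2+\int_{I'}(D+H)\,dt\aleq h^2 .
\end{equation}
Thus $\|\partial_tu\|_{L^2}$ is bounded on $I'$. By Corollary~\ref{co:compact} and continuity in $L^2$, the set $\{u(t):t\in I'\}$ is bounded in $C^{0,\alpha}$ and relatively compact in $W^{s,p}$. Hence $t\mapsto u(t)$ is continuous in $W^{s,p}$. H\"older continuity in time follows from the bound $\|w\|_{L^\infty}\aleq\rho^\alpha+\rho^{-n/2}h$, valid for all $\rho\le1$.

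By convexity, $0\le\E(v)-\E(u)-\E'(u)[v-u]\le D$. Thus \eqref{eq:EL} and \eqref{eq:lambda} give
\[
 \left|\E(v)-\E(u)+\int_X\partial_tu\cdot(v-u)\right|\aleq D+H .
\]
We integrate over $[t_1,t_2]$, divide by $h$, and let $h\to0$, using \eqref{eq:timediff}.
\end{proof}

\subsection{Proof of Lemma~\ref{la:confine}}\label{s:confine}
By \eqref{eq:lip}, $|\dd\bar u|\aleq\delta|x-y|/r$ for $|x-y|\le r/2$. For the other pairs we compare both values with $c_x:=(u(t_0))_{B(x,r)}$ and use
\[
 |\bar u(y)-c_x|^p\aleq\fint_{B(y,r)}|u(t_0)-c_x|^p .
\]
Fubini's theorem, \eqref{eq:kernel}, and \eqref{eq:jensen} then give $e(\bar u)\aleq\delta^pr^{-n}=\delta^p/\tau$.

Set $z:=u-\bar u$. For almost every $t\in I$, Proposition~\ref{pr:elliptic} gives
\begin{equation}\label{eq:zholder}
 |\dd z(x,y)|\aleq\delta\brac{\frac{|x-y|}{\varrho(t)}}^\alpha\qquad\text{for }|x-y|\le\frac{\varrho(t)}2 .
\end{equation}
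By \eqref{eq:rho} there is such a time $t'$ in the first half of $I$ with $r\le8\varrho(t')$. Then $|u(t')-A_ru(t')|\aleq\delta$. Moreover, $\|u(t)-u(t_0)\|_{L^2}^2\le\tau\delta^{2p}$ on $I$, so $|A_ru(t')-\bar u|\aleq\delta^p$. For small $\delta$ we conclude that $|z(t')|\le\kappa/2$. We propagate this bound by a De Giorgi iteration.

\emph{Step 1: a level set inequality.}
Let $k\in[\kappa^2/2,\kappa^2]$, $\phi:=(|z|^2-k)_+$, and $\psi:=\phi^p$. Write $\langle g\rangle:=\frac12(g(x)+g(y))$. Then $\dd(\psi z)=\langle\psi\rangle\dd z+\langle z\rangle\dd\psi$, and for $\dd u\ne0$,
\[
 J(\dd u)\cdot\dd(\psi z)=\langle\psi\rangle\brac{|\dd u|^p-J(\dd u)\cdot\dd\bar u}+|\dd u|^{p-2}\brac{\tfrac12\dd(|z|^2)+\dd\bar u\cdot\langle z\rangle}\dd\psi .
\]
We have $\dd(|z|^2)\,\dd\psi\ge0$ and $|\dd\psi|\aleq\langle\psi\rangle^{1-\frac1p}|\dd z|$. If $|\dd u|>|\dd\bar u|$, the two terms containing $\dd\bar u$ are therefore bounded by $C\langle\psi\rangle^{1-\frac1p}|\dd u|^{p-1}|\dd\bar u|$. If $|\dd u|\le|\dd\bar u|$, both the left-hand side and $\langle\psi\rangle|\dd u|^p$ are bounded in absolute value by $C|\dd\bar u|^p$. All terms vanish if $\phi(x)=\phi(y)=0$. By Young's inequality,
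\[
 \E'(u)[\psi z]\ge\frac12\int\psi\,e(u)-C\int_{\{\phi>0\}}e(\bar u).
\]
Where $|z|\le2\kappa$ we have $|\lambda_u\cdot z|\le\frac12e(u)$. So testing \eqref{eq:EL} with $\psi z$ gives
\[
 \frac d{dt}\int\phi^{p+1}\le\frac C\tau\,|\{\phi>0\}|+C\int_{\{|z|>2\kappa\}}e(u).
\]

From here on, constants may depend on $\kappa$ but not on $\delta$. Take a maximal $\varrho$-separated subset $\{x_i\}$ of $\{|z|>2\kappa\}$. The balls $B(x_i,\varrho)$ cover this set, and on each of them $\int e(u)\le1$. The balls $B(x_i,\varrho/2)$ are disjoint. By \eqref{eq:zholder} we have $\phi\ge\kappa^2$ on them if $\delta$ is small. Hence
\[
 \int_{\{|z|>2\kappa\}}e(u)\le C\varrho^{-n}\int\phi^{p+1}.
\]
Since $\phi(t')=0$, Gronwall's lemma and \eqref{eq:rho} give, on $\tilde I:=[t',t_0+\tau]$,
\begin{equation}\label{eq:level}
 \sup_{\tilde I}\int\phi^{p+1}\le\frac C\tau\int_{\tilde I}|\{\phi(t)>0\}|\,dt .
\end{equation}

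\emph{Step 2: iteration.}
Let $\phi_j$ correspond to $k_j:=\kappa^2(1-2^{-j-1})$, and set
\[
 Y_j:=\frac1\tau\sup_{\tilde I}\int\phi_j^{p+1}.
\]
On $\{\phi_{j+1}(t)>0\}$ we have $\phi_j\ge\kappa^22^{-j-2}$, so this set has measure at most $C^{j+1}\tau Y_j$. If it is not empty, then by \eqref{eq:zholder} we have $\phi_j\ge\kappa^22^{-j-3}$ on a ball of radius $C^{-j-1}\varrho(t)$. In that case $1\le C^{j+1}\tau Y_j\,\varrho(t)^{-n}$. In either case, for almost every $t\in\tilde I$,
\[
 |\{\phi_{j+1}(t)>0\}|\le C^{j+1}\tau^2\,Y_j^2\,\varrho(t)^{-n}.
\]
By \eqref{eq:level} and \eqref{eq:rho}, $Y_{j+1}\le C^{j+1}Y_j^2$. By Chebyshev's inequality and \eqref{eq:osc},
\[
 Y_0\le\frac C\tau\sup_{t\in I}\brac{\|u(t)-u(t_0)\|_{L^2}^2+\|u(t_0)-\bar u\|_{L^p}^p}\le C\delta^p .
\]
For small $\delta$ it follows that $Y_j\to0$. Thus $|z|\le\kappa$ on $X\times\tilde I$, which contains $X\times I^+$.\qed

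\section{Existence and uniqueness: Proof of Theorem~\ref{th:main}}\label{s:proof}
Set $\eps:=\frac{\delta^p}{3p}$. For fixed $R$, the functional $p\,\E(u)-\Sm(u,R)$ is Lipschitz with respect to the $L^2$-distance on maps into $\n$. Hence, for $u,v\in W^{s,p}(X,\n)$,
\begin{equation}\label{eq:Scompare}
 \Sm(v,R)\le\Sm(u,R)+p\big(\E(v)-\E(u)\big)+C_R\|u-v\|_{L^2}.
\end{equation}
Suppose that a weak solution satisfies $\limsup\E(u(t))<\E(u(t_0))+\eps$ as $t\to t_0$ from the right, or from both sides. Then \eqref{eq:Scompare} shows that \eqref{eq:nonconc} holds, for some $R$, in a right or two-sided neighborhood of $t_0$, respectively.

\subsection{Uniqueness}
Let $u$ and $v$ be weak solutions with continuous slices and the same initial value, both satisfying \eqref{eq:jumps}. Admissible solutions are of this kind. If $u\ne v$, let $t_0$ be the last time up to which they agree. For all small $\tau$, both are $\delta$-small on $[t_0,t_0+\tau]$. By Proposition~\ref{pr:stability} and the Cauchy--Schwarz inequality,
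\[
 \|w(t_0+\tau)\|_{L^2}^2\le\brac{\frac32}^j\|w(t_0+2^{-j}\tau)\|_{L^2}^2\le\brac{\frac34}^j\tau\int_{t_0}^{t_0+\tau}\|\partial_tw\|_{L^2}^2
\]
for every $j$. So $w(t_0+\tau)=0$ for all small $\tau$, a contradiction.

\subsection{Regularity}\label{s:structure}
Let $u$ be admissible on $[0,T)$. Let $T_1<\dots<T_m$ be the positive times at which $\lim_{t\uparrow T_i}\E(u(t))\ge\E(u(T_i))+\eps$. Then $m\le\E(u_0)/\eps$, and Corollary~\ref{co:regular} applies at every other positive time. The energy is nonincreasing and lower semicontinuous, hence right-continuous. By uniform convexity, $t\mapsto u(t)$ is right-continuous in $W^{s,p}$. This proves (1), (2), and (3). In particular,
\begin{equation}\label{eq:dissipation}
 \int_0^T\|\partial_tu\|_{L^2}^2\le\E(u_0).
\end{equation}

\subsection{Existence}
We use minimizing movements. In order to apply Proposition~\ref{pr:elliptic} we need the following lemma, which is proved in Appendix~\ref{a:min}. For minimizers of the energy itself, with $p\ge2$ and the standard kernel, continuity was shown in \cite{MS23}.

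\begin{lemma}\label{la:min}
Let $h>0$ and $g\in W^{s,p}(X,\n)$. Then $\E(u)+\frac1{2h}\|u-g\|_{L^2}^2$ has a minimizer $u$ in $W^{s,p}(X,\n)$. It is continuous and has tension $\frac1h\Pi(u)(u-g)$.
\end{lemma}

Let $u^0:=u_0$, and let $u^j$ be a minimizer for $g=u^{j-1}$. Set $u_h(t):=u^j$ for $t\in((j-1)h,jh]$, and let $\hat u_h$ be the piecewise affine interpolation of the $u^j$. By minimality,
\[
 \E(u_h(t))+\frac12\int_0^t\|\partial_t\hat u_h\|_{L^2}^2\le\E(u_0),\qquad
 \|u_h(t)-u_h(t')\|_{L^2}^2\le2\,\E(u_0)\,(|t-t'|+h).
\]
By the compact embedding, along a sequence $h\to0$ we have $u_h(t)\to u(t)$ in $L^2$ for every $t$, and $\partial_t\hat u_h\rightharpoonup\partial_tu$ in $L^2(X\times(0,\infty))$. The limit takes values in $\n$ and satisfies $u(0)=u_0$ and $\E(u(t))\le\E(u_0)$. The tensions $f_h=\Pi(u_h)\partial_t\hat u_h$ converge weakly to $\Pi(u)\partial_tu=\partial_tu$.

By \eqref{eq:Scompare} there are $R,T>0$ such that $u_h(t)$ satisfies \eqref{eq:nonconc} for all $t,h\le T$. By Fatou's lemma so does $u(t)$. In view of \eqref{eq:CS}, Corollary~\ref{co:compact} applies to $u_h(t)$, $0<t\le T$, along any subsequence on which $\|f_h(t)\|_{L^2}$ is bounded. For almost every $t$ there is such a subsequence, again by Fatou's lemma. So $u$ has continuous slices.

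For every $M$ and every $t\in(0,T]$, the same corollary gives
\[
 \mathbf 1_{\{\|f_h(t)\|_{L^2}\le M\}}\,[u_h(t)-u(t)]\to0 .
\]
The set of times with $\|f_h(t)\|_{L^2}>M$ has measure at most $2\E(u_0)M^{-2}$. Hence $[u_h(t)-u(t)]\to0$ in measure on $(0,T)$, and almost everywhere along a subsequence. By Lemma~\ref{la:equation} and dominated convergence we can pass to the limit in \eqref{eq:EL}, integrated against a bounded function of time.

Thus, for each fixed $\vp$, equation \eqref{eq:EL} holds with $f=\partial_tu$ for almost every $t$. The exceptional set can be chosen independently of $\vp$, because the sets $\{\|\vp\|_{L^\infty}\le k\}$ are separable in $W^{s,p}$. So $u$ is a weak solution on $[0,T)$. Its energy is nonincreasing by Corollary~\ref{co:regular} and the bound $\E(u(t))\le\E(u_0)$. Hence $u$ is admissible.

By uniqueness there is a maximal admissible solution, defined on some interval $[0,T^*)$. Suppose that $T^*<\infty$. By \eqref{eq:dissipation} the limit $u(T^*)$ exists in $L^2$, and $\E(u(T^*))\le\lim_{t\uparrow T^*}\E(u(t))$. Restarting from $u(T^*)$ extends $u$ as an admissible solution, a contradiction. This proves Theorem~\ref{th:main}.\qed

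\section{A div-curl estimate and homogeneous targets: Proof of Theorem~\ref{th:homog}}\label{s:homog}
We follow the approach of Mazowiecka and Schikorra \cite[Section 5]{MS18}, who treated $X=\R^n$ with the standard kernel, $p\ge2$, and $f=0$. It combines H\'elein's conservation laws \cite{Helein} with a fractional version of the div-curl estimate of \cite{CLMS}. We need the following form of that estimate on $X$. It is proved in Appendix~\ref{a:divcurl}.

\begin{lemma}\label{la:divcurl}
Let $g,h\in W^{s,p}\cap L^\infty(X)$, and let $h=0$ outside $B(x_0,r)$, where $r\le r_0$. Then there is $\psi\in W^{s,p}\cap L^2$, vanishing outside $B(x_0,2r)$, such that
\[
 \|\dd\psi-g(x)\,\dd h\|_{L^p(\mu)}\aleq\Co(g,r)^{\frac1p}\,[h],\qquad\|\psi\|_{L^2}\aleq r^{\frac n2}\|g\|_{L^\infty}[h].
\]
\end{lemma}

In particular, if $F\in L^{p'}(\mu)$ annihilates all differences $\dd\psi$, then $|\iint F\,g(x)\,\dd h\,d\mu|\aleq\|F\|_{L^{p'}(\mu)}\Co(g,r)^{1/p}[h]$; compare \cite[Theorem 2.1]{MS18}. Adding the values of $\dd\psi-g(x)\dd h$ at $(x,y)$ and $(y,x)$, we also get
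\begin{equation}\label{eq:product}
 \|\dd g\,\dd h\|_{L^p(\mu)}\aleq\Co(g,r)^{\frac1p}\,[h].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:homog}]
Let the antisymmetric matrices $\mathfrak a_i$ form a basis of the Lie algebra of the group. The vectors $\mathfrak a_ia$ span $T_a\n$. So there are smooth maps $Y_i:\n\to\R^N$ with
\[
 \Pi(a)\xi=\sum_i(\xi\cdot\mathfrak a_ia)\,Y_i(a).
\]
Let $u$ have tension $f$, and set $F_i:=J(\dd u)\cdot\mathfrak a_iu(x)$. Since $J(\dd u)\cdot\mathfrak a_i\dd u=0$, testing \eqref{eq:tension} with $\psi\,\mathfrak a_iu$ gives the conservation law
\begin{equation}\label{eq:conservation}
 \iint F_i\,\dd\psi\,d\mu=-\int_X(f\cdot\mathfrak a_iu)\,\psi .
\end{equation}
By truncation it holds for all $\psi\in W^{s,p}\cap L^2$.

We use the notation \eqref{eq:notation} with $r$ small, and set $\vp:=\eta^p(u-c)$ and $G:=\int_{B_{Lr}}e(u)$. We may assume $G\le1$. By \eqref{eq:cutoff}, $[\vp]^p\aleq G$. Splitting $J(\dd u)$ into its tangential and normal parts at $u(x)$,
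\[
 \E'(u)[\vp]=\sum_i\iint F_i\,Y_i(u(x))\cdot\dd\vp\,d\mu+\iint\Pi^\perp(u(x))J(\dd u)\cdot\dd\vp\,d\mu .
\]
By \eqref{eq:secant}, H\"older's inequality, and \eqref{eq:product}, the last term is at most $C\,\Co(u,2r)^{1/p}G$. By Lemma~\ref{la:divcurl}, $Y_i(u(x))\cdot\dd\vp=\dd\psi_i+R_i$, where
\[
 \|R_i\|_{L^p(\mu)}\aleq\Co(u,2r)^{\frac1p}G^{\frac1p},\qquad\|\psi_i\|_{L^2}\aleq r^{\frac n2},
\]
and $R_i$ vanishes unless $x$ or $y$ lies in $B_{4r}$. With \eqref{eq:conservation} we find
\[
 \E'(u)[\vp]\le C\,\Co(u,2r)^{\frac1p}\,G+Cr^{\frac n2}\|f\|_{L^2}.
\]
For small $r$ the coefficient of $G=\Theta+\int_{B_r}e(u)$ is at most $\frac14$. Then \eqref{eq:cacc} gives \eqref{eq:hole}, and $u$ is H\"older continuous by Lemma~\ref{la:hole}.
\end{proof}

\section{A discontinuous critical point: Proof of Theorem~\ref{th:example}}\label{s:example}
Discontinuous solutions of critical $n$-Laplace systems with antisymmetric potential were recently found in \cite{Schlagenhauf,MartinoSchikorra}. Our example uses a feature of the nonlocal energy: if the curvature of $\n$ varies, arcs of equal length have chords of different lengths. We prescribe the map and find the kernel by duality.

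Let $t:=\log|\zeta|\in\R$, where $\zeta\in\R^n$ is a stereographic coordinate on $\Sp^n$. In this section $t$ is not a time variable. The measure $|x-y|^{-2n}dx\,dy$ is M\"obius invariant. On functions of $(t,t')$ it becomes $k(\sigma)\,dt\,dt'$, where $\sigma:=t-t'$ and
\[
 k(\sigma)=\int_{\Sp^{n-1}}\int_{\Sp^{n-1}}(2\cosh\sigma-2\,\omega\cdot\omega')^{-n}\,d\omega\,d\omega' .
\]
The function $k$ is even and positive. It is $O(|\sigma|^{-n-1})$ at zero and decays exponentially. In particular $|\sigma|^p(1+|\sigma|)^Ck(\sigma)$ is integrable for every $C$.

Let $\gamma:\R\to\n$ be a periodic arclength parametrization, and let $V:=\frac1{24}|\gamma''|^2$. By assumption $V$ is not constant. Fix $\beta\in(\frac1p,\frac13)$. For a large number $T$ set
\[
 a(t):=(T^2+t^2)^{-\frac\beta2},\qquad\theta(t):=\int_0^ta,\qquad u_0:=\gamma(\theta(t)).
\]
The ratios $a(t)/a(t')$ and $a(t')/a(t)$ are at most $1+|\sigma|$, and $a\in L^p(\R)$. So $u_0$ has finite energy. Since $\theta(t)\to\pm\infty$ as $t\to\pm\infty$, it is discontinuous at both poles.

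Set $\ell:=\theta(t)-\theta(t')$, $m:=\frac12(\theta(t)+\theta(t'))$, and
\[
 \Phi(m,\ell):=\frac1p\left|\gamma\brac{m+\tfrac\ell2}-\gamma\brac{m-\tfrac\ell2}\right|^p .
\]
For $\phi\in C_c^\infty(\R)$ the integrand of the first variation is the symmetric function
\[
 \mathcal L\phi(t,t'):=J(\dd u_0)\cdot\dd\big(\phi\,\gamma'(\theta)\big)=\Phi_\ell\,\dd\phi+\Phi_m\,\frac{\phi(t)+\phi(t')}2 .
\]

\begin{lemma}\label{la:almost}
If $T$ is large enough, then
\[
 \left|\iint\mathcal L\phi\;k\,dt\,dt'\right|\le\vartheta\iint|\mathcal L\phi|\,k\,dt\,dt'\qquad\text{for all }\phi\in C_c^\infty(\R).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:example}]
By Lemma~\ref{la:almost} and the Hahn--Banach theorem in $L^1(k\,dt\,dt')$, there is a function $b(t,t')$ with $|b|\le\vartheta$ and $\iint(1+b)\,\mathcal L\phi\;k=0$ for all $\phi\in C_c^\infty(\R)$. Since $\mathcal L\phi$ is symmetric, we may take $b$ symmetric. Let $K:=(1+b)|x-y|^{-2n}$. Then
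\begin{equation}\label{eq:critical}
 \E'(u_0)[\phi\,\gamma'(\theta)]=0
\end{equation}
for these $\phi$.

Every test field $\Pi(u_0)\vp$ has the form $\phi\,\gamma'(\theta)$ with $\phi\in W^{s,p}\cap L^\infty(\Sp^n)$. Both $K$ and $u_0$ are invariant under the orthogonal maps fixing the poles. By averaging, we may therefore assume that $\phi$ depends only on $t$. Such a $\phi$ is a limit of functions in $C_c^\infty(\R)$, both in $W^{s,p}$ and boundedly almost everywhere. To see this, multiply by a cutoff $\chi(t/R)$, whose energy is $O(R^{1-p})$, and mollify. So \eqref{eq:critical} holds for all test fields, and $u_0$ has tension zero.

The map $u_0$, regarded as constant in time, is a weak solution with constant energy. Its slices are not continuous, so it differs from the solution of Theorem~\ref{th:main}.
\end{proof}

\subsection{Proof of Lemma~\ref{la:almost}}
We write $o(1)$ for quantities that tend to zero as $T\to\infty$, uniformly in $t$ and $\phi$. The constants in $O(\cdot)$ may contain a fixed power of $1+|\sigma|$. The functions $a$ and $\theta$ are evaluated at $t$. Since $\beta<\frac13$,
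\[
 a=o(1),\qquad|a'|\le a^{1+\frac1\beta}=o(1)\,a^4,\qquad\ell=a\sigma+O(a^4\sigma^2).
\]
Taylor expansion gives $\Phi=\frac1p|\ell|^p-V(m)|\ell|^{p+2}+O(|\ell|^{p+4})$, with the corresponding expansions of the first derivatives. Therefore
\begin{equation}\label{eq:expansion}
\begin{split}
 \Phi_\ell&=J(\ell)+O(a^{p+1}|\sigma|^{p+1}),\\
 \Phi_m&=-V'(\theta)\,a^{p+2}|\sigma|^{p+2}+O(a^{p+3}|\sigma|^{p+2}).
\end{split}
\end{equation}
Set
\[
 P:=\iint_{|\sigma|\le3}(a|\sigma|)^{p-1}|\dd\phi|\,k,\qquad Q:=\int a^{p+2}|\phi|,\qquad S:=\iint|\mathcal L\phi|\,k .
\]
We need two auxiliary estimates. The first is
\begin{equation}\label{eq:shifts}
 \Omega(\sigma):=\int a^{p-1}|\phi(t)-\phi(t-\sigma)|\,dt=O(P).
\end{equation}
Indeed, $\int_1^3\Omega\aleq P$, and $\Omega(\sigma)\aleq\Omega(\sigma+\sigma')+\Omega(\sigma')$ for $\sigma\in[0,1]$ and $\sigma'\in[1,2]$. Averaging in $\sigma'$ gives \eqref{eq:shifts} for $\sigma\in[0,1]$. The general case follows from the triangle inequality.

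The second estimate is that, for a fixed periodic function $U\in C^{1,1}(\R)$,
\begin{equation}\label{eq:periodic}
 \left|\int a^{p+2}\,U'(\theta)\,\phi\right|+\left|\int a^{p+2}\,U'(\theta)\,|\phi|\right|\le o(1)(P+Q).
\end{equation}
To see this, let $Y:=a^{p+1}U(\theta)$. Then $a^{p+2}U'(\theta)=Y(t+1)-Y(t)+O(a^{p+3})$ and $|Y|\le o(1)\,a^{p-1}$. We move the difference onto $\phi$ or $|\phi|$ and use \eqref{eq:shifts}.

\emph{Step 1: $|\iint\mathcal L\phi\;k|\le o(1)(P+Q)$.}
For fixed $\sigma$,
\[
 \int J(\ell)\,\dd\phi\,dt=\int\phi(t)\Big(J\big(\theta(t)-\theta(t-\sigma)\big)-J\big(\theta(t+\sigma)-\theta(t)\big)\Big)dt .
\]
The last factor is $o(1)\,O(a^{p+2}|\sigma|^p)$, because $a'=o(1)a^4$. So the term $J(\ell)\dd\phi$ contributes $o(1)Q$. The remainder in $\Phi_\ell$ contributes $o(1)P$, where we use \eqref{eq:shifts} for $|\sigma|>3$. By symmetry and \eqref{eq:expansion}, the term containing $\Phi_m$ equals
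\[
 -\brac{\int|\sigma|^{p+2}k\,d\sigma}\int a^{p+2}V'(\theta)\,\phi+o(1)Q ,
\]
and \eqref{eq:periodic} applies.

\emph{Step 2: $P+Q\aleq S$.}
For $|\sigma|\le3$ we have $|\Phi_\ell|\approx(a|\sigma|)^{p-1}$. So \eqref{eq:expansion} gives $P\aleq S+Q$.

Now let $\sigma\in[1,\frac32]$. Take the value of $\mathcal L\phi/\Phi_\ell$ at $(t,t-2\sigma)$ and subtract its values at $(t,t-\sigma)$ and $(t-\sigma,t-2\sigma)$. The terms $\dd\phi$ cancel. By \eqref{eq:expansion}, what remains is
\[
 -6\sigma^3V'(\theta)\,a^3\phi(t)+O\big(a^4|\phi(t)|\big)+O\Big(a^3\sum_{j=1,2}|\phi(t)-\phi(t-j\sigma)|\Big).
\]
Multiplying by $a^{p-1}$ and integrating in $t$ and $\sigma$, we obtain
\[
 \int a^{p+2}\,|V'(\theta)|\,|\phi|\aleq S+o(1)(P+Q).
\]
Write $|V'|=c_0+U'$, where $c_0>0$ is the mean value of $|V'|$ and $U$ is periodic. By \eqref{eq:periodic}, $Q\aleq S+o(1)(P+Q)$. For large $T$ this gives $P+Q\aleq S$.

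The two steps together prove the lemma.\qed

\appendix
\section{Continuity of minimizers: Proof of Lemma~\ref{la:min}}\label{a:min}
A minimizer $u$ exists by the direct method, and the variations $\pi(u+t\vp)$ give its tension. For the continuity we build a competitor by averaging with a variable radius, as in \cite{SU}.

We use the notation \eqref{eq:notation}. Let $v:=u-\eta(u-c)$. Then $\dd v=(1-\eta(x))\dd u-(u(y)-c)\dd\eta$, so \eqref{eq:cutoff} gives $\int_{B_{4r}}e(v)\aleq\Theta$. Set
\[
 \rho(x):=\tfrac14(4r-|x-x_0|)_+,\qquad\tilde v(x):=A_{\rho(x)}v(x)\quad\text{for }x\in B_{4r},
\]
and $\tilde v:=v=u$ outside $B_{4r}$.

If $|x-y|\le\rho(x)/4$, then by \eqref{eq:lip} and \eqref{eq:osc},
\[
 |\dd\tilde v|^p\aleq|x-y|^p\rho(x)^{n-p}\,e(v)(x).
\]
The same holds with $x$ and $y$ interchanged. For the remaining pairs, \eqref{eq:osc} gives
\[
 |\dd\tilde v|^p\aleq|\dd v|^p+\rho(x)^ne(v)(x)+\rho(y)^ne(v)(y).
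\]
Integrating with \eqref{eq:kernel}, we obtain $\int_{B_{4r}}e(\tilde v)\aleq\Theta$.

Next we check that $\tilde v$ is close to $\n$. If $x\in B_{4r}\setminus B_{3r}$, then $B(x,\rho(x))\subset Z$ and $v=u$ on this ball. So $\operatorname{dist}(\tilde v(x),\n)\aleq\Os_{\rho(x)}u(x)\aleq\Theta^{1/p}$. If $x\in B_{3r}$, then $\rho(x)\ge r/4$, and by \eqref{eq:jensen}
\[
 |\tilde v(x)-c|+\operatorname{dist}(c,\n)\aleq\fint_{B_{4r}}|u-c|\aleq\Theta^{\frac1p}.
\]
Since $\Theta\le\Co(u,Lr)$, the map $\pi(\tilde v)$ is a competitor for all small $r$, uniformly in $x_0$. It agrees with $u$ outside $B_{4r}$. By minimality,
\[
 \int_{B_r}e(u)\le2\int_{B_{4r}}e(\pi(\tilde v))+C\,\frac{r^n}h\aleq\Theta+\frac{r^n}h .
\]
Thus $u$ is continuous by Lemma~\ref{la:hole}.\qed

\section{The div-curl estimate: Proof of Lemma~\ref{la:divcurl}}\label{a:divcurl}
The function $\psi$ is a paraproduct. Set $r_j:=2^{-j}r$, $\omega:=\Co(g,r)^{1/p}$, $g_j:=A_{r_j}g$, and
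\[
 h_0:=A_rh,\qquad h_j:=A_{r_j}h-A_{r_{j-1}}h\quad(j\ge1),\qquad\psi:=\sum_{j\ge0}g_jh_j .
\]
All $h_j$ vanish outside $B(x_0,2r)$. Let $H_j:=\Os_{4r_j}h$ for $j\ge1$, and $H_0(x):=\big(\fint_{B(x,4r)}|h|^p\big)^{1/p}$. By \eqref{eq:lip}, for $|x-y|\le r_j/2$,
\[
 |h_j(x)|\aleq H_j(x),\qquad|\dd h_j|\aleq\frac{|x-y|}{r_j}H_j(x),\qquad|\dd g_j|\aleq\frac{|x-y|}{r_j}\,\omega .
\]

Define $\tilde H_j$ like $H_j$, but with radius $5r_j$, and set $c_j:=r_j^{-n/p}\|\tilde H_j\|_{L^p}$. By Fubini's theorem,
\[
 c_j^p\aleq r_j^{-2n}\iint_{|x-y|<10r_j}|\dd h|^p\,dx\,dy\qquad\text{for }j\ge1 .
\]
Since $h$ vanishes on $B(x_0,Lr)\setminus B(x_0,r)$, estimate \eqref{eq:jensen} gives $c_0^p\aleq r^{-n}\|h\|_{L^p}^p\aleq[h]^p$. Hence $\sum_jc_j^p\aleq[h]^p$.

We also have $|h_j|\aleq[h]$ and, by H\"older's inequality, $\|h_j\|_{L^1}\aleq2^{-jn/p}r^n[h]$. So the series for $\psi$ converges absolutely in $L^2$ and in $L^p$, and the $L^2$-bound follows.

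Next, $H_j(x)^p\aleq\fint_{B(x,r_j)}\tilde H_j^p$, and the mean value of $|g-g_j|^p$ on any ball of radius $r_j$ is at most $C\omega^p$. By Fubini's theorem,
\begin{equation}\label{eq:gH}
 \int_X\big(|g-g_j|+\omega\big)^pH_j^p\aleq\omega^p\,r_j^n\,c_j^p .
\end{equation}
Since $h=\sum_jh_j$, we have $\dd\psi-g(x)\dd h=\sum_jR_j$, where
\begin{align}
 R_j&=(g_j(x)-g(x))\,\dd h_j+h_j(y)\,\dd g_j\label{eq:near}\\
 &=(g_j(x)-g(x))\,h_j(x)-(g_j(y)-g(x))\,h_j(y).\label{eq:far}
\end{align}
Let $S_0:=\{|x-y|>r_1\}$, and $S_k:=\{r_{k+1}<|x-y|\le r_k\}$ for $k\ge1$.

For $k>j$ we use \eqref{eq:near}. With \eqref{eq:kernel} and \eqref{eq:gH},
\[
 \iint_{S_k}|R_j|^p\,d\mu\aleq2^{-(k-j)(p-n)}\,\omega^pc_j^p .
\]
For $k\le j$ we use \eqref{eq:far}. By \eqref{eq:lip}, $|g_j(y)-(g)_{B(y,r_k)}|\aleq(1+j-k)\,\omega$. So \eqref{eq:jensen} gives
\[
 \int_{|x-y|>r_{k+1}}|g_j(y)-g(x)|^pK(x,y)\,dx\aleq(1+j-k)^p\,\omega^p\,r_k^{-n}.
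\]
Together with \eqref{eq:gH} we find
\[
 \iint_{S_k}|R_j|^p\,d\mu\aleq(1+j-k)^p\,2^{-(j-k)n}\,\omega^pc_j^p .
\]
Both bounds decay geometrically in $|j-k|$. By Young's inequality for sequences,
\[
 \|\dd\psi-g(x)\dd h\|_{L^p(\mu)}^p\aleq\omega^p\sum_jc_j^p\aleq\omega^p[h]^p .
\]
Since $g$ is bounded, this also shows that $\psi\in W^{s,p}$.\qed

\end{document}
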